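\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\ux}{\underline x}
\newcommand{\uy}{\underline y}
\newcommand{\Ai}{A_\infty}
\newcommand{\Rh}{\widehat{R^+}}
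\newcommand{\perfd}{\mathrm{perfd}}
\newcommand{\ep}{e_{\perfd}}
\newcommand{\sg}{s_{\perfd}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Uniqueness of normalized length]{Uniqueness of normalized length, and applications to perfectoid signature and perfectoid Hilbert--Kunz multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the absolute integral closure of a complete local domain of residue characteristic $p$ carries exactly one finite length function up to scaling, and we compute this function by quasilength. We deduce that perfectoid signature and perfectoid Hilbert--Kunz multiplicity do not depend on the choices used to define them, as conjectured by Cai, Lee, Ma, Schwede and Tucker. We extend both invariants to all Noetherian local rings of residue characteristic $p$ and prove the conjectures of the same authors on localization, flat extensions and semicontinuity. We also prove, with no $\mathbb Q$-Gorenstein hypothesis, that the signature is positive exactly when the ring has a BCM-regular boundary. As an application, complete pure subrings of regular rings have such a boundary, and hence finite local \'etale fundamental group.
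\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Kunz \cite{Kun76} measured the singularities of a local ring $(R,\m)$ of characteristic $p>0$ by the growth of the colength of $\m^{[p^e]}$. The leading coefficient, whose existence is due to Monsky \cite{Mon83}, is the Hilbert--Kunz multiplicity $e_{\mathrm{HK}}(R)$. Its companion is the $F$-signature $s(R)$ \cite{HL02,Tuc12}. Both numbers improve under localization and can only worsen under flat extension \cite{Kun76,Yao06}, and both are semicontinuous \cite{Smi16,Pol18,Lyu}. For $F$-finite rings, $s(R)>0$ is equivalent to strong $F$-regularity \cite{AL03}, and so to the existence of a strongly $F$-regular log $\mathbb Q$-Gorenstein pair $(R,\Delta)$ \cite{SS10}. In that case $1/s(R)$ bounds the local \'etale fundamental group \cite{CST18}.

Cai, Lee, Ma, Schwede and Tucker \cite{CLMST} found versions of these invariants in mixed characteristic. Let $R$ be a complete local domain with perfect residue field $k$. Choose a system of parameters $\ux=p,x_2,\dots,x_d$, let $A=W(k)[[x_2,\dots,x_d]]\subseteq R$, and let $\Ai$ be the perfectoid ring obtained by adjoining all $p$-power roots of $\ux$. With $R^{\Ai}_{\perfd}=(R\otimes_A\Ai)_{\perfd}$ and with $\lambda_\infty$ denoting Faltings' normalized length over $\Ai$, they define
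\[
e^{\ux}_{\perfd}(I)=\lambda_\infty\big(R^{\Ai}_{\perfd}/IR^{\Ai}_{\perfd}\big)
\]
for $\m$-primary ideals $I$. They also define a signature $s^{\ux}_{\perfd}(R)$, and prove that
\begin{equation}\label{eq:inf}
s^{\ux}_{\perfd}(R)=\inf_{I\subsetneq J}\big(e^{\ux}_{\perfd}(I)-e^{\ux}_{\perfd}(J)\big)
\end{equation}
\cite[Proposition 4.0.23]{CLMST}. They show that these numbers detect regularity, that the signature detects BCM-regularity of $\mathbb Q$-Gorenstein rings, and that its reciprocal bounds the local fundamental group.

The construction depends on $\ux$. The main conjecture of \cite[\S8]{CLMST} is that the numbers do not. Three further conjectures there predict the behavior under localization, under flat extensions, and in families. Independence was known in special cases, such as parameter ideals and tame quotient singularities \cite{CLMST}. Cai, Fayolle, Ma, Schwede, Smirnov, Tucker and Waldron \cite{CFMSSTW} recently defined the signature of pairs and proved a general transformation rule for fixed $\ux$; they record that independence is unknown. The work of OpenAI and of Ma on Serre's positivity conjecture identifies the normalized \emph{Euler characteristic} of a perfect complex with its Dutta multiplicity, which does not involve $\ux$; see \cite{OAI26} and \cite[\S2]{Ma26}. This does not treat individual lengths, or modules of infinite projective dimension such as $R/\m$.

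We prove all four conjectures. They follow from a uniqueness theorem on the absolute integral closure $R^+$. A \emph{length function} is a function on $\m$-power torsion modules, with values in $[0,\infty]$, which is additive in exact sequences and is determined by finitely generated submodules. The \emph{quasilength} $\cL_J(M)$ of Hochster and Huneke \cite{HH09} is the least number of factors in a filtration of $M$ by cyclic modules killed by $J$.

\begin{mainthm}[Theorem \ref{thm:unique}]\label{A}
Let $(R,\m)$ be a complete local domain of dimension $d$ and residue characteristic $p>0$. There is a length function $\lambda_R$ on $R^+$ such that $\lambda_R(R^+/(\uy))=e(\uy;R)$ for every system of parameters $\uy$. Every length function on $R^+$ that is finite on $R^+/\m R^+$ is a constant multiple of $\lambda_R$. If $\ux$ is a system of parameters, with $x_1=p$ in mixed characteristic, then for finitely generated $M$
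\[
\lambda_R(M)=e(\ux;R)\cdot\lim_{n\to\infty}\frac{\cL_{(x_1^{1/p^n},\dots,x_d^{1/p^n})}(M)}{p^{nd}}.
\]
\end{mainthm}

We put $\ep(I)=\lambda_R(R^+/IR^+)$ and define $\sg(R)$ by the formula \eqref{eq:inf}. Summing over the components of the completion extends these definitions to every Noetherian local ring of residue characteristic $p$ (Definition \ref{def:inv}). In characteristic $p$ we recover $e_{\mathrm{HK}}$.

\begin{mainthm}[Theorem \ref{thm:indep}]\label{B}
Let $R$ be a complete local domain of mixed characteristic with perfect residue field. Then $e^{\ux}_{\perfd}(I)=\ep(I)$ and $s^{\ux}_{\perfd}(R)=\sg(R)$ for every choice of $\ux$.
\end{mainthm}

The converse in \cite[Theorem B]{CLMST} produces no boundary divisor when $R$ is not $\mathbb Q$-Gorenstein, and its authors expected that one exists. We confirm this, and we show that their notions of strong BCM-regularity agree.

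\begin{mainthm}[Theorem \ref{thm:positive}, cf.\ \cite{AL03,SS10}]\label{C}
For a complete local domain $R$ of residue characteristic $p>0$, the following are equivalent.
\begin{enumerate}[\rm(a)]
\item For each $0\ne c\in R^+$ there is $e$ such that $R\xrightarrow{1\mapsto c^{1/p^e}}\cB$ is pure for all perfectoid big Cohen--Macaulay $R^+$-algebras $\cB$.
\item $\sg(R)>0$.
\item $R$ is normal, and there is a $\mathbb Q$-divisor $\Delta\ge0$ such that $K_R+\Delta$ is $\mathbb Q$-Cartier and $(R,\Delta)$ is BCM-regular.
\end{enumerate}
\end{mainthm}

The next two theorems settle the other three conjectures.

\begin{mainthm}[Theorem \ref{thm:loc}, cf.\ \cite{Kun76,Yao06}]\label{D}
Let $R$ be a Noetherian local ring of residue characteristic $p>0$.
\begin{enumerate}[\rm(a)]
\item If $Q\ni p$ is a prime with $\hgt Q+\dim R/Q=\dim R$, then $\ep(R_Q)\le\ep(R)$ and $\sg(R_Q)\ge\sg(R)$.
\item If $R\to S$ is a flat local map of Noetherian local rings, then $\ep(R)\le\ep(S)$ and $\sg(R)\ge\sg(S)$.
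\end{enumerate}
\end{mainthm}

\begin{mainthm}[Theorem \ref{thm:semi}, cf.\ \cite{Smi16,Pol18,Lyu}]\label{E}
Let $T$ be an excellent locally equidimensional ring. On $V(p)\subseteq\Spec T$, the function $Q\mapsto\ep(T_Q)$ is upper semicontinuous and the function $Q\mapsto\sg(T_Q)$ is lower semicontinuous.
\end{mainthm}

Section \ref{sec:app} contains two applications. The locus where a BCM-regular boundary exists is open. Such a boundary also descends to pure subrings, which therefore satisfy the finiteness theorems of \cite{CLMST} for fundamental groups and class groups.

We indicate the idea behind Theorem \ref{A}. Length over $\Ai$ sees only the sum of the contributions of the Galois conjugates of a module. To separate them we prove an inequality of Izumi type for perfectoidizations: an element that is small for one conjugate of the order valuation is small for all of them. It follows that a definite proportion of every module can be filled exactly by the ``cubes'' $R^+/(\ux^{1/p^n})$. A covering argument then fills the whole module up to an arbitrarily small error. Such a filtration consists of finitely many equations, so it can be compared with other length functions and spread out over an open set.

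\section{Preliminaries}

We fix a prime $p$, and $q$ always denotes a power of $p$. Complete local rings are Noetherian of residue characteristic $p$. We write $\ell$ for length and $e(\uy;R)$ for Hilbert--Samuel multiplicity. For $t\in\mathbb Z[1/p]_{>0}$ we write $\ux^t$ for $x_1^t,\dots,x_d^t$. In a normal domain, the ideal $(\ux^t)$ does not depend on the choice of roots. A system of parameters of a local domain is \emph{adapted} if the domain has characteristic $p$ or if $x_1=p$. For a field $R$ we let $\lambda_R$ be the dimension over $R^+$. Our statements about domains are then trivial, so in their proofs we assume $d\ge1$.

\subsection{Length functions and quasilength}
Let $D$ be a ring with elements $x_1,\dots,x_d$ that have compatible $p$-power roots. A module is \emph{torsion} if each of its elements is killed by a power of $(\ux)$. A \emph{length function} on $D$ assigns to each torsion module $M$ a value $\mu(M)\in[0,\infty]$, with $\mu(0)=0$. It is additive on short exact sequences, and $\mu(M)$ is the supremum of $\mu(N)$ over the finitely generated $N\subseteq M$.

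A \emph{$J$-chain} in $M$ is a generating sequence $u_1,\dots,u_n$ with $Ju_i\subseteq Du_1+\dots+Du_{i-1}$ for all $i$. So $\cL_J(M)$ is the least length of a $J$-chain. For finitely generated torsion $M$ put
\[
\tau_D(M)=\inf_q\ q^{-d}\,\cL_{(\ux^{1/q})}(M).
\]
The terms do not increase with $q$, because $D/(\ux^{1/q})$ has an $(\ux^{1/pq})$-chain of length $p^d$. So the infimum is a limit. The function $\tau_D$ does not increase under quotients or extension of scalars, and $\tau_D(M)\le\tau_D(M')+\tau_D(M/M')$ for finitely generated $M'\subseteq M$.

Suppose that $D=\varinjlim D_i$ modulo each power of $(\ux)$, and that $M=\varinjlim M_i$, where the $M_i$ are torsion $D_i$-modules generated by the images of one finite set. A chain involves only finitely many relations, so
\begin{equation}\label{eq:colim}
\tau_D(M)=\inf_i\tau_{D_i}(M_i).
\end{equation}
The first lemma is a form of the construction in \cite{Fal02} and \cite[\S14.5]{GR}.

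\begin{lemma}\label{lem:extend}
Let $D_i\to D$ be ring maps, and let $\lambda_i$ be additive nonnegative functions on torsion $D_i$-modules. Suppose $\tau_D(D\Sigma)=\inf_i\lambda_i(D_i\Sigma)$ for every finite subset $\Sigma$ of a torsion $D$-module. Then $\tau_D$ extends to a length function on $D$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_D$, and let $\lambda(M)$ be the supremum of $\tau(N)$ over finitely generated $N\subseteq M$. Let $M$ be finitely generated and let $M'\subseteq M$ be any submodule. If $N=D\Sigma'\subseteq M'$ and $\Sigma\supseteq\Sigma'$ generates $M$, additivity gives $\lambda_i(D_i\Sigma)\ge\tau(N)+\tau(M/M')$ for all $i$. Hence $\tau(M)\ge\lambda(M')+\tau(M/M')$. On the other hand $\tau(M)\le\tau(N)+\tau(M/N)$, and $\inf_N\tau(M/N)=\tau(M/M')$ by \eqref{eq:colim}. Thus
\[
\tau(M)=\lambda(M')+\tau(M/M').
\]
Taking $M'=M$ shows that $\lambda$ extends $\tau$. For arbitrary $M'\subseteq M$, apply this identity to $N\cap M'\subseteq N$ and take the supremum over finitely generated $N\subseteq M$.
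\end{proof}

\begin{lemma}\label{lem:rigid}
Suppose $\tau_D$ extends to a length function $\lambda$ with $\lambda(D/(\ux^t))=t^d$ for all $t$. Let $\rho\ge0$ be a function on finitely generated torsion modules such that
\begin{equation}\label{eq:sub}
\rho(M'')\le\rho(M)\le\rho(M')+\rho(M'')\quad\text{if $M'\to M\to M''\to0$ is exact.}
\end{equation}
Suppose that for some constant $c$ we have $\rho\big((D/(\ux^t))^a\big)=cat^d$ for all $a\ge0$ and all $t$. Then $\rho\le c\lambda$, with equality on finitely presented modules. If $\rho$ is a length function, then $\rho=c\lambda$.
\end{lemma}

\begin{proof}
An $(\ux^{1/q})$-chain of length $n$ gives $\rho(M)\le cnq^{-d}$. So $\rho\le c\lambda$. Choose an exact sequence $0\to K\to U\to M\to0$ with $U=(D/(\ux^t))^a$. If $M$ is finitely presented then $K$ is finitely generated, and
\[
c\lambda(U)=\rho(U)\le\rho(K)+\rho(M)\le c\lambda(K)+c\lambda(M)=c\lambda(U).
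\]
So equality holds throughout. If $\rho$ is a length function, then $\rho\le c\lambda$ on all torsion modules, and this argument applies to every finitely generated $M$.
\end{proof}

\subsection{Absolute integral closures}
Let $(R,\m)$ be a complete local domain. We write $\Rh$ for the \emph{$\m$-adic} completion of $R^+$; the two rings have the same torsion modules. Big Cohen--Macaulay algebras are assumed to be balanced. Let $S\subseteq R^+$ be a finite extension of $R$. We use the following results.
\begin{enumerate}
\item[(R1)] The ring $\Rh$ is a perfectoid big Cohen--Macaulay $S$-algebra \cite{HH92,Bha20}; for the completion see \cite[Corollary 8.5.3]{BH93} and \cite[Proposition 2.1.11(e)]{CS24}. So $\Rh$ is flat over every regular subring over which $S$ is finite. Also, for a system of parameters $\uy$ of $S$, the module $R^+/(y_1^{a_1},\dots,y_d^{a_d})$ has a filtration with $a_1\cdots a_d$ factors isomorphic to $R^+/(\uy)$.
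\item[(R2)] (Brian\c con--Skoda.) If $J\subseteq S$ is primary to the maximal ideal and has $h$ generators, then $\overline{J^n}\subseteq J^{n-h}R^+$ for $n>h$. See \cite{RVS}, which builds on work of Heitmann, and \cite{HH95} in characteristic $p$.
\item[(R3)] (Gabber's construction, \cite[\S2.5]{CLMST}.) Let $v$ be a real valuation on $\Rh$ that is positive on $\m$, and let $I\subseteq R$ be an ideal. If $c_ju\in I\Rh$ with $c_j,u\in R^+$ and $v(c_j)\to0$, then $u\in I\cB$ for some perfectoid big Cohen--Macaulay $R^+$-algebra $\cB$.
\end{enumerate}

\subsection{Perfectoidization}
Let $P$ be a perfectoid ring, let $g\in P$, and let $\g=(g)_{\perfd}$. This radical ideal contains $g$ and is idempotent modulo each $p^n$. A map is an \emph{almost isomorphism} if $\g$ kills its kernel and cokernel. Let $S$ and $S'$ be finite and finitely presented $P$-algebras. We need three results of Bhatt and Scholze \cite{BS22}.
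\begin{enumerate}
\item[(P1)] The ring $S_{\perfd}$ is the initial perfectoid $S$-algebra. Its formation commutes with $p$-completed base change along maps of perfectoid rings \cite[Proposition 8.13, Corollary 8.14, Theorem 10.11]{BS22}.
\item[(P2)] If $S\to S'$ is an isomorphism after inverting $g$, then $S_{\perfd}\to S'_{\perfd}$ is an almost isomorphism modulo each $p^n$ \cite[Corollary 8.12]{BS22}.
\item[(P3)] Suppose a finite group $G$ acts on $S$ and $S[1/g]$ is $G$-Galois over $P[1/g]$. Put $B=S_{\perfd}$. Then $\g B^G$ lies in the image of $P$. The map $B\otimes_PB\to\prod_GB$, $a\otimes b\mapsto(a\,\sigma b)_\sigma$, is an almost isomorphism modulo each $p^n$ \cite[Theorem 10.9]{BS22}.
\end{enumerate}

\subsection{Normalized length for arbitrary residue fields}\label{ss:A}
Let $k$ be a field of characteristic $p$ with Cohen ring $\Lambda$. Let $(A,\m)$ be either $k[[x_1,\dots,x_d]]$, or $\Lambda[[x_2,\dots,x_d]]$ with $x_1=p$. Lift a $p$-basis of $k$ to the coefficient ring. Fix in $A^+$ compatible $p$-power roots of these lifts and of the $x_i$.

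An index $\alpha$ consists of a power $q_\alpha$ of $p$ and a finite set of the lifts. Let $A_\alpha$ be obtained from $A$ by adjoining the $q_\alpha$-th roots of these lifts and of all the $x_i$. The $A_\alpha$ form a directed system of complete regular local rings, with finite free transition maps and with maximal ideals $\m_\alpha=(\ux^{1/q_\alpha})$. Let $\Ai$ be the $\m$-adic completion of their union. It is also the $\m$-adic completion of the usual perfectoid tower over the perfection of $k$, so it is perfectoid. When $k$ is perfect, it agrees with the ring $\Ai$ of \cite{CLMST} modulo every power of $\m$.

The valuations $\operatorname{ord}_{\m_\alpha}/q_\alpha$ are compatible and define a valuation $v$. The graded ring $\gr A_\alpha$ is a polynomial ring in variables $X_i^{1/q_\alpha}$, and the maps between these graded rings are flat. Extend $v$ to the fraction field of $A^+$, and let $\Omega$ be the completion of that field. We obtain maps $\Ai\to\widehat{A^+}\to\Omega$. Looking at monomials shows that
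\begin{equation}\label{eq:box}
\{c\in\Ai: v(c)\ge dt\}\subseteq(\ux^t)\Ai\subseteq\{c\in\Ai:v(c)\ge t\}.
\end{equation}
In particular $\Ai\to\Omega$ is injective.

\begin{lemma}\label{lem:faltings}
The function $\tau_{\Ai}$ extends to a length function $\lambda_\infty$, which is Faltings' normalized length when $k$ is perfect. It has the following properties.
\begin{enumerate}[\rm(a)]
\item $\lambda_\infty(N\otimes_{A_\alpha}\Ai)=\ell(N)/q_\alpha^d$ for $A_\alpha$-modules $N$ of finite length.
\item $\lambda_\infty(\Ai/(c,\ux^t))\le v(c)\,(dt)^{d-1}$ for $c\in\Ai$.
\item If $c_j\in\Ai$ and $v(c_j)\to0$, then $\lambda_\infty(M)=\sup_j\lambda_\infty(c_jM)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ be a finite subset of a torsion module. A composition series of $A_\alpha\Sigma$ gives an $(\ux^{1/q_\alpha})$-chain in $\Ai\Sigma$. Conversely, an $(\ux^{1/q})$-chain of length $n$ in $\Ai\Sigma$ is a chain in $A_\alpha\Sigma$ for large $\alpha$, and then $\ell(A_\alpha\Sigma)\le n(q_\alpha/q)^d$. So $\tau_{\Ai}(\Ai\Sigma)$ is the infimum of the non-increasing family $\ell_{A_\alpha}(A_\alpha\Sigma)/q_\alpha^d$, and Lemma \ref{lem:extend} applies. For perfect $k$ this is the formula of \cite[Lemma 2.2.4]{CLMST}. Flatness gives (a).

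For (b), we may take $c\in A_\alpha$ and assume that $tq_\alpha$ is an integer. Put $n=dtq_\alpha$, so that $\m_\alpha^n\subseteq(\ux^t)$. The length of $A_\alpha/(c,\m_\alpha^n)$ is the number of monomials whose degree lies in $[n-q_\alpha v(c),n)$. This is at most $q_\alpha v(c)n^{d-1}$. Finally, (b) shows that $\lambda_\infty(N/c_jN)\to0$ for each finitely generated $N\subseteq M$, which gives (c).
\end{proof}

\section{Uniqueness of normalized length}

We first approximate $A^+$ by perfectoidizations $B$ of finite Galois covers. We then prove the Izumi type inequality on $B$, and use it to show that normalized length on $B$ equals $\tau_B$. Theorem \ref{A} follows by passing to the limit.

\begin{notation}\label{not:level}
We keep the notation of \S\ref{ss:A}. Let $K_\alpha$ be the fraction field of $A_\alpha$, and put $K_\infty=\bigcup K_\alpha$. A \emph{level} is a pair $(\alpha,L)$, where $L\subseteq\Omega$ is a finite Galois extension of $K_\alpha$ with $L\cap K_\infty=K_\alpha$. For any finite Galois extension $L/K_\alpha$, the groups $\Gal(LK_\beta/K_\beta)$ stabilize, so $(\beta,LK_\beta)$ is a level for large $\beta$. Hence the levels are directed by inclusion, and they exhaust the separable closure of $K_\infty$.

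Given a level, let $G=\Gal(L/K_\alpha)$ and $r=|G|$. Let $S$ be the integral closure of $A_\alpha$ in $L$, and put
\[
B=(S\otimes_{A_\alpha}\Ai)_{\perfd}.
\]
By (P1) there is a map $B\to\widehat{A^+}\to\Omega$. We write $v(b)$ for the value of the image of $b\in B$. Choose $0\ne g\in A_\alpha$ such that $S[1/g]$ is $G$-Galois over $A_\alpha[1/g]$, and put $\g=(g)_{\perfd}\subseteq\Ai$. Since $g\in\g$ and $\g\subseteq\g^2+\m^N\Ai$ for all $N$, the ideal $\g$ contains elements of arbitrarily small value.
\end{notation}

The $\m$-adic completion of $\varinjlim B$ is perfectoid. By (P1) it is the initial $\m$-adically complete perfectoid algebra over $\bigcup S$. The ring $\widehat{A^+}$ has the same property, since $A^+$ is $\bigcup S$ or, in characteristic $p$, its perfection. Therefore
\begin{equation}\label{eq:levels}
A^+/\m^NA^+=\varinjlim B/\m^NB\qquad\text{for all }N.
\end{equation}

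\subsection{An Izumi type inequality}
We fix a level, and put $\lambda_B=\lambda_\infty/r$. This is a length function on $B$.

\begin{lemma}\label{lem:free}
There are elements $c\in\Ai$ of arbitrarily small value for which there exist $\Ai$-linear maps $\varphi\colon\Ai^r\to B$ and $\psi\colon B\to\Ai^r$ with the following properties. Both composites are multiplication by $c$, and each coordinate of $\psi(b)$ has value at least $\min_\sigma v(\sigma b)$.

Consequently $\lambda_B(N\otimes_{\Ai}B)=\lambda_\infty(N)$ for every torsion $\Ai$-module $N$.
\end{lemma}

\begin{proof}
Let $\epsilon\in\g$ satisfy $rv(\epsilon)<1$. By (P3) there are $a_i,b_i\in B$ with $\sum_ia_i\sigma(b_i)\equiv\epsilon\delta_{\sigma,1}$ modulo $\m B$. So the matrix $\big(\sum_i\sigma'(a_i)\sigma(b_i)\big)_{\sigma',\sigma}$ is congruent to $\epsilon$ times the identity, and its determinant has value $rv(\epsilon)$. By the Cauchy--Binet formula we may renumber so that the square matrices $P=(\sigma a_i)_{\sigma,\,i\le r}$ and $Q=(\sigma b_i)_{\sigma,\,i\le r}$ satisfy $v(\det P\det Q)\le rv(\epsilon)$.

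The matrix $Z=Q^{\mathsf T}P=(\Tr(b_ia_j))$ has entries in $B^G$, where $\Tr=\sum_\sigma\sigma$. By (P3), $c=\epsilon\det Z$ lies in $\Ai$, and $v(c)\le(r+1)v(\epsilon)$. Let $\varphi$ send the $i$-th basis vector to $a_i$, and put
\[
\psi(b)=\epsilon\adj(Z)\,\big(\Tr(b_ib)\big)_i=\epsilon\adj(Z)\,Q^{\mathsf T}(\sigma b)_\sigma.
\]
This vector has entries in $\Ai$, of the required value. We have $\psi\varphi=c$ because $\adj(Z)Z=\det Z$. We have $\varphi\psi=c$ because $P\adj(Z)Q^{\mathsf T}=\det Z$. The last assertion follows from Lemma \ref{lem:faltings}(c).
\end{proof}

For Noetherian rings, the next statement is a consequence of Izumi's theorem \cite{Izu85}; compare also \cite{HH91}. The ring $B$ need not be a completed union of Noetherian subrings finite over $A$, so we argue directly.

\begin{proposition}\label{prop:izumi}
There is $\delta>0$ such that, for all $b\in B$ and $0<s\le1$,
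\[
\min_{\sigma\in G}v(\sigma b)<\delta s\quad\Longrightarrow\quad\max_{\sigma\in G}v(\sigma b)<s.
\]
\end{proposition}

\begin{proof}
It suffices to treat $s=1$. Indeed, that case applied to $b^m$ with $m=\lceil1/s\rceil$ gives the general one, with $\delta/2$ in place of $\delta$.

Suppose the case $s=1$ fails. After passing to a subsequence, we find $b_j\in B$ and a nonempty proper subset $\Gamma\subset G$ such that $v(\sigma b_j)\to0$ for $\sigma\in\Gamma$, while $v(\sigma b_j)$ is bounded away from $0$ for $\sigma\notin\Gamma$. Replacing $b_j$ by $b_j^{m_j}$, with $m_j\to\infty$ slowly, we may assume that $v(\sigma b_j)\to\infty$ for $\sigma\notin\Gamma$.

\begin{quote}
\emph{Claim.} For every $y\in S$, the element $z=\prod_{\sigma\in\Gamma}\sigma y$ lies in $K_\alpha$.
\end{quote}

Choose $\epsilon_j\in\g$ with $v(\epsilon_j)\to0$, and put
\[
c_j=\epsilon_j\sum_{|\Gamma'|=|\Gamma|}\ \prod_{\sigma\in\Gamma'}\sigma(b_j),\qquad
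a_j=\epsilon_j\sum_{|\Gamma'|=|\Gamma|}\ \prod_{\sigma\in\Gamma'}\sigma(b_jy),
\]
where $\Gamma'$ runs over subsets of $G$. These elements lie in $\Ai$ by (P3). The terms with $\Gamma'\ne\Gamma$ tend to $0$ in $\Omega$, so
\begin{equation}\label{eq:approx}
v(c_j)\to0,\qquad v(c_jz-a_j)\to\infty.
\end{equation}
By density we may replace $a_j$ and $c_j$ by elements of $\bigcup_\beta A_\beta$ and keep \eqref{eq:approx}. Then $z=\lim a_j/c_j$ is a limit of elements of $K_\infty$. It is also separable over $K_\alpha$. By Krasner's lemma, $z$ lies in the closure $\widehat K_\beta\subseteq\Omega$ of $K_\beta$ for some $\beta$.

We show that every $z\in\widehat K_\beta$ satisfying \eqref{eq:approx}, for some $a_j,c_j\in\bigcup_\gamma A_\gamma$, lies in $A_\beta$. If $z\ne0$, write its initial form as $F/H$ with $F,H\in\gr A_\beta$ homogeneous and coprime. For large $j$ we have $\ini(c_j)F=\ini(a_j)H$ in some $\gr A_\gamma$. The equality $(H):F=(H)$ persists in this flat extension, so $H$ divides $\ini(c_j)$. Thus $\deg H\le v(c_j)$ for all large $j$, and $H$ is a constant. Hence there is $z_0\in A_\beta$ with $v(z-z_0)>v(z)$. The element $z-z_0$ again satisfies a condition of the form \eqref{eq:approx}, so we may repeat the argument. Since $v$ is discrete on $\widehat K_\beta$ and $A_\beta$ is complete, we obtain $z\in A_\beta$. For our element $z$ this gives $z\in L\cap K_\infty=K_\alpha$, which proves the claim.

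Let $y_0\in S$ generate $L$ over $K_\alpha$. Apply the claim to $y=a-y_0$ for all $a\in A_\alpha$. The polynomial $\prod_{\sigma\in\Gamma}(X-\sigma y_0)$ then takes values in $K_\alpha$ at infinitely many points of $K_\alpha$, so its coefficients lie in $K_\alpha$. Its degree is less than $r$, but its roots have degree $r$ over $K_\alpha$. This is a contradiction.
\end{proof}

\subsection{Normalized length via quasilength}

\begin{lemma}\label{lem:tile}
For each $\theta>0$ there is a power $q_0$ of $p$ with the following property. Let $t\le1/\theta$, and let $J\supseteq(\ux^t)$ be an ideal of $B$ with $\lambda_B(B/J)\ge\theta t^d$. Then $cJ\subseteq(\ux^{t/q_0})B$ for elements $c\in\Ai$ of arbitrarily small value.
\end{lemma}

\begin{proof}
Put $s=\theta t/(rd^{d-1})\le1$. Suppose some $b\in J$ has $\min_\sigma v(\sigma b)<\delta s$. By Proposition \ref{prop:izumi}, $v(\prod_\sigma\sigma b)<rs$. Multiplying this norm by a small element of $\g$ gives $c'\in J\cap\Ai$ with $v(c')<rs$. By Lemmas \ref{lem:free} and \ref{lem:faltings}(b),
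\[
\lambda_B(B/J)\le\lambda_\infty(\Ai/(c',\ux^t))<rs(dt)^{d-1}=\theta t^d,
\]
a contradiction. So $\min_\sigma v(\sigma b)\ge\delta s$ for all $b\in J$.

Take $q_0\ge rd^d/(\theta\delta)$, so that $\delta s\ge dt/q_0$. Let $c,\varphi,\psi$ be as in Lemma \ref{lem:free}. By \eqref{eq:box}, the coordinates of $\psi(b)$ lie in $(\ux^{t/q_0})$ for every $b\in J$. Hence $cb=\varphi\psi(b)\in(\ux^{t/q_0})B$.
\end{proof}

\begin{theorem}\label{thm:tiling}
For every finitely generated torsion $B$-module $M$ we have $\tau_B(M)=\lambda_B(M)$.
\end{theorem}

\begin{proof}
Since $\lambda_B(B/(\ux^{1/q}))=q^{-d}$, we have $\lambda_B\le\tau_B$. Let $N\subseteq M$ be a finitely generated $\Ai$-submodule that generates $M$ over $B$. Then
\[
\tau_B(M)\le\tau_{\Ai}(N)=\lambda_\infty(N)\le r\lambda_B(M).
\]
So there is a least constant $\kappa\in[1,r]$ with $\tau_B\le\kappa\lambda_B$. We must show that $\kappa=1$.

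Let $q_0$ be given by Lemma \ref{lem:tile} for $\theta=1/(4r)$. Let $M$ have length $\lambda=\lambda_B(M)>0$. For large $q$, it has a filtration with $n\le2r\lambda q^d$ factors $B/J$, where $J\supseteq(\ux^{1/q})$. Call a factor \emph{full} if its length is at least $\theta q^{-d}$. The other factors contribute at most $n\theta q^{-d}\le\lambda/2$ to $\lambda$. Each factor has length at most $q^{-d}$, so there are at least $\lambda q^d/2$ full factors.

Let $B/J$ be full and put $\nu=(qq_0)^{-d}$. By Lemmas \ref{lem:tile} and \ref{lem:faltings}(c), the image of $J$ in $B/(\ux^{1/qq_0})$ has length zero. So the quotient $B/(J,\ux^{1/qq_0})$ of $B/J$ has length exactly $\nu$, and its value under $\tau_B$ is at most $\nu$. The kernel of the quotient map is finitely generated. Hence
\[
\tau_B(B/J)\le\nu+\kappa\big(\lambda_B(B/J)-\nu\big).
\]
Summing over all factors gives
\[
\tau_B(M)\le\kappa\lambda-(\kappa-1)\nu\,\frac{\lambda q^d}{2}=\Big(\kappa-\frac{\kappa-1}{2q_0^d}\Big)\lambda.
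\]
The constant on the right does not depend on $M$. By minimality, $\kappa=1$.
\end{proof}

\subsection{The length function on $R^+$}

\begin{proposition}\label{prop:Aplus}
The function $\tau_{A^+}$ extends to a length function $\lambda_A$ on $A^+$, which is invariant under the $A$-automorphisms of $A^+$. Every length function that is finite on $A^+/\m A^+$ is a multiple of $\lambda_A$. Moreover
\[
\lambda_A(M\otimes_B\widehat{A^+})=\lambda_B(M),\qquad\lambda_A(N\otimes_{\Ai}\widehat{A^+})=\lambda_\infty(N)
\]
for finitely presented torsion $B$-modules $M$ and all torsion $\Ai$-modules $N$.
\end{proposition}

\begin{proof}
By \eqref{eq:colim}, \eqref{eq:levels} and Theorem \ref{thm:tiling}, Lemma \ref{lem:extend} applies to the maps $B\to\widehat{A^+}$. The same three facts give $\lambda_A(A^+/(\ux^t))=t^d$. Automorphisms over $A$ preserve the ideals $(\ux^{1/q})$, so they preserve $\tau_{A^+}$.

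If a length function $\mu$ has $\mu(A^+/(\ux))=c<\infty$, then $\mu(A^+/(\ux^t))=ct^d$ by (R1). So $\mu=c\lambda_A$ by Lemma \ref{lem:rigid}. The last two formulas follow from Lemma \ref{lem:rigid} for $D=B$ and $D=\Ai$. In the second case $\rho$ is a length function, since $\widehat{A^+}$ is flat over every $A_\alpha$.
\end{proof}

Now let $(R,\m)$ be a complete local domain. Choose a subring $A$ as in \S\ref{ss:A}, with the same residue field, over which $R$ is finite and generically separable. In characteristic $p$ this uses the Cohen--Gabber theorem \cite{KS18}. From now on $r$ denotes the rank of $R$ over $A$. Put $\lambda_R=r\lambda_A$, a length function on $R^+=A^+$.

\begin{lemma}\label{lem:compare}
There is $0\ne g\in A$ such that, for all $\m$-primary ideals $I$ and all ideals $J$ of $R$,
\begin{enumerate}[\rm(a)]
\item $|\lambda_R(R^+/IR^+)-\ell(R/I)|\le r\,\ell(R/(I,g))$;
\item $g\,(IR^+:_{R^+}J)\subseteq(I:_RJ)R^+$.
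\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ run over the $r$ embeddings $R\to R^+$ over $A$, and let $S$ be a finite extension containing their images. The map $R\otimes_AS\to\prod_\sigma S$ is generically an isomorphism. So there is an $R\otimes_AS$-linear map in the other direction such that both composites are multiplication by some $0\ne g\in A$. Extending scalars gives such maps between $X=R\otimes_A\Rh$ and $Y=\prod_\sigma\Rh$.

By Proposition \ref{prop:Aplus}, $\lambda_A(X/IX)=\ell(R/I)$ and $\lambda_A(Y/IY)=r\lambda_A(R^+/IR^+)$. The cokernels of the two maps between $X/IX$ and $Y/IY$ are killed by $g$, and are generated over $X$ by at most $r$ elements. So they have length at most $r\,\ell(R/(I,g))$. This proves (a).

Generators of $J$ give an injection $R/(I:J)\to(R/I)^a$. It stays injective after tensoring with $X$, which is flat over $R$ by (R1). Multiplication by $g$ on $\Rh$ factors $R$-linearly through $X$. So $g$ kills the kernel after tensoring with $\Rh$, which proves (b).
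\end{proof}

\begin{theorem}\label{thm:unique}
Theorem \ref{A} holds. In particular, $\lambda_R$ does not depend on $A$.
\end{theorem}

\begin{proof}
Let $\uy$ be a system of parameters. By (R1), $\lambda_R(R^+/(\uy^n))=n^d\lambda_R(R^+/(\uy))$. Lech's limit formula gives $\ell(R/(\uy^n))/n^d\to e(\uy;R)$, while $\ell(R/(\uy^n,g))=O(n^{d-1})$. Hence $\lambda_R(R^+/(\uy))=e(\uy;R)$ by Lemma \ref{lem:compare}(a). Uniqueness is Proposition \ref{prop:Aplus}.

Any adapted system $\ux$ gives a subring $A'\subseteq R$ as in \S\ref{ss:A}. By uniqueness, $\lambda_R$ is a multiple of $\lambda_{A'}$. Evaluating at $R^+/(\ux)$ shows that the factor is $e(\ux;R)$. This is the quasilength formula.
\end{proof}

We record one consequence. For $0\ne c\in R$ and $N\ge1$,
\begin{equation}\label{eq:small}
\lim_{m\to\infty}\lambda_R\big(R^+/(c^{1/m},\m^N)\big)=0.
\end{equation}
Indeed, a nonunit $c$ extends to a system of parameters $c,y_2,\dots,y_d$ with $y_i\in\m^N$. By (R1), the length is then at most $e(c,y_2,\dots,y_d;R)/m$.

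\section{Perfectoid signature and Hilbert--Kunz multiplicity without choices}

In this section we define the two invariants in general, compare them with those of \cite{CLMST}, and study base change.

\begin{definition}\label{def:inv}
Let $(R,\m)$ be a Noetherian local ring of dimension $d$ and residue characteristic $p$. For an ideal $I$ of finite colength put
\[
\ep(I;R)=\sum_{\p}\ell(\widehat R_\p)\,\lambda_{\widehat R/\p}\big((\widehat R/\p)^+/I(\widehat R/\p)^+\big),
\]
where $\p$ runs over the primes of $\widehat R$ with $\dim\widehat R/\p=d$. Put $\ep(R)=\ep(\m;R)$, and
\[
\sg(R)=\inf_{I\subsetneq J}\big(\ep(I;R)-\ep(J;R)\big),
\]
where $I$ and $J$ have finite colength.
\end{definition}

Both invariants are unchanged by completion. A composition series of $J/I$ gives
\begin{equation}\label{eq:filt}
\ell(J/I)\,\sg(R)\le\ep(I;R)-\ep(J;R)\le\ell(J/I)\,\ep(R).
\end{equation}
If $R$ is a complete local domain of characteristic $p$, then Frobenius is an automorphism of $R^+$, and uniqueness gives $\ep(I^{[q]})=q^d\ep(I)$. Lemma \ref{lem:compare}(a) then shows that $\ep(I)=e_{\mathrm{HK}}(I)$.

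\begin{theorem}\label{thm:indep}
Let $R$ be a complete local domain of mixed characteristic with perfect residue field. For every choice of $\ux$ and every $R$-module $M$ of finite length,
\[
\lambda_\infty\big(M\otimes_RR^{\Ai}_{\perfd}\big)=\lambda_R(M\otimes_RR^+).
\]
In particular, Theorem \ref{B} holds.
\end{theorem}

\begin{proof}
Let $A=W(k)[[x_2,\dots,x_d]]$, and choose $0\ne g\in A$ with $R[1/g]$ \'etale over $A[1/g]$. The map $R\otimes_A\Rh\to\prod_\sigma\Rh$ is an isomorphism after inverting $g$. By (P1) and (P2),
\[
R^{\Ai}_{\perfd}\otimes_{\Ai}\Rh\longrightarrow\prod_\sigma\Rh
\]
is an almost isomorphism modulo each $p^n$. Almost zero torsion modules are killed by every $g^{1/p^e}$, so they have length zero by \eqref{eq:small}. Proposition \ref{prop:Aplus} now gives
\[
\lambda_\infty\big(M\otimes_RR^{\Ai}_{\perfd}\big)=\sum_\sigma\lambda_A(M\otimes_{R,\sigma}R^+)=r\lambda_A(M\otimes_RR^+)=\lambda_R(M\otimes_RR^+).
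\]
Take $M=R/I$ for the multiplicity, and use \eqref{eq:inf} for the signature.
\end{proof}

The rational and relative rational signatures of \cite{CLMST} are defined in terms of $e^{\ux}_{\perfd}$, so they are also independent of $\ux$.

\begin{proposition}\label{prop:base}
Let $(R,\m,k)\to(R',\m')$ be a local map of Noetherian local rings of the same dimension and of residue characteristic $p$, with $\m R'$ of finite colength. Let $\ux$ be a system of parameters of $R$.
\begin{enumerate}[\rm(a)]
\item If $R$ and $R'$ are complete domains, then $\ep(IR')/e(\ux;R')=\ep(I)/e(\ux;R)$.
\item If the map is flat, then $\ep(IR')=\ell(R'/\m R')\ep(I)$. Moreover $\ep(R)\le\ep(R')$ and $\sg(R)\ge\sg(R')$.
\item Suppose $R$ is excellent. Let $\p_j$ be its primes of maximal dimension, and let $R_j$ be the normalization of $R/\p_j$. Then
\[
\ep(I;R)=\sum_j\ell(R_{\p_j})\sum_{\n}[k(\n):k]\,\ep(IR_{j,\n};R_{j,\n}),
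\]
where $\n$ runs over the maximal ideals of $R_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The map is injective for dimension reasons, so it extends to $R^+\to R'^+$. The ratio $e(\ux;R')/e(\ux;R)$ is the same for all $\ux$: this will follow from the assertion for one $\ux$ by taking $I$ to be a parameter ideal. So take $\ux$ adapted, and apply Lemma \ref{lem:rigid} to $\rho(M)=\lambda_{R'}(M\otimes_{R^+}R'^+)$.

(b) We may assume that both rings are complete. Each prime $\p'$ of maximal dimension in $R'$ lies over such a prime $\p$ of $R$, and $\ell(R'_{\p'})=\ell(R_\p)\,\ell(R'_{\p'}/\p R'_{\p'})$. For fixed $\p$,
\[
\sum_{\p'}\ell(R'_{\p'}/\p R'_{\p'})\,e(\ux;R'/\p')=e(\ux;R'/\p R')=\ell(R'/\m R')\,e(\ux;R/\p).
\]
Together with (a), this gives the formula. The inequalities follow from it and from \eqref{eq:filt} over $R'$, since $\ell(JR'/IR')=\ell(R'/\m R')\,\ell(J/I)$.

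(c) The ring $\widehat R/\p_j\widehat R$ is reduced and equidimensional, and the completions of the $R_{j,\n}$ are the normalizations of its components \cite[7.8.3]{EGA}. Apply (a) to each of these finite birational maps.
\end{proof}

By (b), both invariants of a ring are at least as good as those of any flat extension with the same maximal ideal, and the multiplicity can be computed after passing to a perfect residue field.

\begin{lemma}\label{lem:normal}
If $\sg(R)>0$, then $\widehat R$ is a normal Cohen--Macaulay domain.
\end{lemma}

\begin{proof}
Assume that $R$ is complete, and let $I$ be any ideal. Suppose $u\in R$ lies in $I\widehat{(R/\p)^+}$ for all $\p$ of maximal dimension. Then $\ep(I+\m^n)=\ep(I+\m^n+(u))$, so $u\in I+\m^n$ for all $n$, and $u\in I$. The case $I=0$ shows that $R$ is reduced and equidimensional. The case where $I$ is generated by a nonzerodivisor shows that $R$ is normal. All ideals are then contracted from $\Rh$, so $R$ is Cohen--Macaulay by (R1).
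\end{proof}

For perfect residue fields, the next result is \cite[Theorem F]{CLMST}. We need it in general.

\begin{proposition}\label{prop:bcm}
Let $R$ be a complete local domain, let $I\subseteq R$ be $\m$-primary, and let $u\in R^+$. Then $\lambda_R\big((I,u)R^+/IR^+\big)=0$ if and only if $u\in I\cB$ for some perfectoid big Cohen--Macaulay $R^+$-algebra $\cB$.
\end{proposition}

\begin{proof}
Choose an integer $t$ with $(\ux^t)\subseteq I$, and work modulo $(\ux^t)$. By \eqref{eq:levels}, the element $u$ and generators of $I$ come from some level $B$. Let $I_B\subseteq B$ be generated by these generators and $\ux^t$, and put $J=(I_B:u)$. Apply Proposition \ref{prop:Aplus} to $B/I_B$ and $B/(I_B,u)$. It shows that the length in question is $r\lambda_B(B/J)$.

Suppose $\lambda_B(B/J)=0$. Then $J\cap\Ai$ has elements of arbitrarily small value. Otherwise, by \eqref{eq:box}, the submodule $\Ai/(J\cap\Ai)$ would surject onto some $\Ai/(\ux^{1/q})$. We may choose these elements in $R^+$ by approximation, and (R3) gives $\cB$.

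Conversely, suppose that $u\in I\cB$ and $\lambda_B(B/J)>0$. The ring $C=\cB/(\ux^t)$ is faithfully flat over $\Ai/(\ux^t)$, because $\cB$ is big Cohen--Macaulay. By (P3), the natural map
\[
M\otimes_{\Ai}C\longrightarrow\prod_{\sigma\in G}M\otimes_{B,\sigma}C
\]
is an almost isomorphism for every $B/(\ux^t)$-module $M$. So $-\otimes_BC$ is almost exact, and multiplication by $u$ is an almost injection $C/JC\to C/IC$. This map is zero, so $\g\subseteq JC$. By Lemma \ref{lem:tile}, there is $q_0$ such that $c\g\subseteq(\ux^{t/q_0})C$ for elements $c\in\Ai$ of arbitrarily small value. Faithful flatness gives $c\g\subseteq(\ux^{t/q_0})\Ai$. This contradicts \eqref{eq:box}, since $\g$ also has elements of arbitrarily small value.
\end{proof}

\section{BCM-regular boundaries via perfectoid signature}

The signature is an infimum over infinitely many ideals. In this section we rewrite it as a supremum over anticanonical $\mathbb Q$-divisors. This yields Theorem \ref{C}, and later lower semicontinuity. The proof uses duality to produce approximate anticanonical sections, and then replaces them by actual ones.

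\begin{lemma}\label{lem:dual}
Let $R$ be a complete local domain, and put $M^\vee=\Hom_{R^+}(M,H^d_\m(R^+))$. For a map $\theta$ of finitely presented torsion $R^+$-modules, $\lambda_R(\im\theta)=\lambda_R(\im\theta^\vee)$.
\end{lemma}

\begin{proof}
By (R1), $(R^+/(\uy))^\vee\cong R^+/(\uy)$ for every system of parameters $\uy$ of a finite extension of $R$. So Lemma \ref{lem:rigid} applies to $\rho(M)=\lambda_R(M^\vee)$, and gives $\lambda_R(M^\vee)=\lambda_R(M)$ for finitely presented $M$. Now use $\ker\theta^\vee=(\operatorname{coker}\theta)^\vee$.
\end{proof}

\begin{notation}\label{not:can}
Let $T$ be an excellent normal Cohen--Macaulay local domain of residue characteristic $p$, and let $\omega\subseteq T$ be an ideal that is a canonical module. Put $R=\widehat T$ and fix an embedding $T^+\subseteq R^+$. Let $\ux$ be any system of parameters of $T$, and let $w\in\omega$ represent a generator of the socle of $\omega/\ux\omega$. Put $\fb_m=(w^m:_T\omega^m)$. Let $\fb\subseteq R^+$ be the ideal generated by all $f\in T^+$ such that $f^m\in\fb_m$ for some $m\ge1$.

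For an ideal $\mathfrak a\subseteq R^+$, write $\lambda(\mathfrak a/\ux)$ for $\lambda_R\big((\mathfrak a+(\ux))/(\ux)\big)$. For an integer $t\ge1$, put
\[
\eta_t=(x_1\cdots x_d)^{t-1}w\otimes1\in(\omega/\ux^t\omega)\otimes_TR^+,
\]
and let $\fc_t\subseteq R^+$ be the preimage of the ideal $\{\phi(w):\phi\in\Hom_T(\omega,R^+/(\ux^t))\}$.
\end{notation}

\begin{lemma}\label{lem:ct}
With notation as above, $\lambda_R(R^+c\,\eta_t)=\lambda(c\,\fc_t/\ux)$ for all $c\in R^+$. Moreover $\sg(T)=\inf_t\lambda(\fc_t/\ux)$.
\end{lemma}

\begin{proof}
Consider the map $R^+/(\ux)\to(\omega/\ux^t\omega)\otimes R^+$ with $1\mapsto c\eta_t$. Its dual is the map $\Hom_T(\omega,R^+/(\ux^t))\to R^+/(\ux)$ given by $\phi\mapsto c\phi(w)$. So Lemma \ref{lem:dual} gives the first assertion.

Let $E$ be the injective hull of the residue field, with socle generator $\eta$. For a nonzero submodule $N\subseteq E$ of finite length, let $s_N$ be the length of the submodule of $N\otimes R^+$ generated by $\eta\otimes1$. It does not increase as $N$ grows. Cyclic submodules $N\cong R/I$ are cofinal, since $R$ is approximately Gorenstein \cite{Hoc77}. For these, $s_N=\ep(I)-\ep(I+(u))$, where $u$ represents the socle. So $\inf_Ns_N\ge\sg(T)$.

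Conversely, given $I\subsetneq J$, choose $u\in J\setminus I$ with $\m u\subseteq I$, and a map $R/I\to E$ with $u\mapsto\eta$. Its image $N$ has $s_N\le\ep(I)-\ep(J)$. Hence $\sg(T)=\inf_Ns_N$. The submodules $\omega/\ux^t\omega$ of $E$ are cofinal as well, which gives the second assertion.
\end{proof}

The passage from an ideal to monomials through (R2) in the next proof is also used, for thresholds, in \cite{CFMSSTW}.

\begin{lemma}\label{lem:algebraize}
Let $g$ be as in Lemma \ref{lem:compare}. Then $\fb\subseteq\fc_t$ for all $t$. For each $m\ge1$, we have $(gw)^{1/m}\fc_t\subseteq\fb+(\ux)$ for all large $t$.
\end{lemma}

\begin{proof}
Suppose $f^m\in\fb_m$. Then $(fz/w)^m\in T$ for all $z\in\omega$. So $z\mapsto fz/w$ is a map $\omega\to R^+$ that sends $w$ to $f$, and $f\in\fc_t$.

Now fix $m$ and put $N=2dm$. The ideals $((w^m,\ux^t):_R\omega^m)$ decrease with $t$, and their intersection is $\fb_mR$. By Chevalley's lemma they lie in $\fb_mR+(\ux^{Nm})$ for large $t$. Fix such a $t$, and let $f\in\fc_t$. The relation $z\phi(w)=w\phi(z)$ gives $f\omega\subseteq(w,\ux^t)R^+$, so $f^m\omega^m\subseteq(w^m,\ux^t)R^+$. By Lemma \ref{lem:compare}(b),
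\[
gf^m\in(\fb_m,\ux^{Nm})R^+.
\]

Let $z_1,\dots,z_l\in T$ be nonzero generators of $\fb_m$. Put $h=l+d$ and $n=2hm$. In a sufficiently large finite extension of $R$, let $J$ be the ideal generated by the $h$ elements $z_i^{1/mn}$ and $x_j^{N/n}$. Then $gf^m\in J^{mn}$, so $g^{1/m}f\in\overline{J^n}$. By (R2), $g^{1/m}f\in J^{n-h}R^+$.

Consider a monomial of degree $n-h$ in the generators of $J$. If its degree in the $x_j^{N/n}$ is at least $dn/N$, then it lies in $(\ux)$. Otherwise it is a multiple of $\prod z_i^{a_i/mn}$, where $a=\sum a_i$ satisfies
\[
n\ge a\ge n-h-dn/N=n-n/m.
\]
Put $F=w^{1/m}\prod z_i^{a_i/mn}$. Then $F^{mn}=w^n\prod z_i^{a_i}\in T$, and
\[
F^{mn}\omega^{mn}\subseteq w^{n+ma}T\subseteq w^{mn}T.
\]
So $F\in\fb$. We conclude that $w^{1/m}J^{n-h}\subseteq\fb+(\ux)$.
\end{proof}

\begin{theorem}\label{thm:formula}
With notation as in Notation \ref{not:can},
\[
\sg(T)=\lambda(\fb/\ux)=e(\ux;T)-\lambda_R\big(R^+/(\fb+(\ux))\big).
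\]
\end{theorem}

\begin{proof}
Lemmas \ref{lem:ct} and \ref{lem:algebraize} give $\sg(T)\ge\lambda(\fb/\ux)$. Put $c=(gw)^{1/m}$ and take $t$ large. Since $\m\eta_t=0$, the same lemmas give
\[
\sg(T)\le\lambda_R(R^+\eta_t)\le\lambda_R(R^+c\,\eta_t)+\lambda_R(R^+/(c,\m))\le\lambda(\fb/\ux)+\lambda_R(R^+/(c,\m)).
\]
The last term tends to $0$ as $m\to\infty$, by \eqref{eq:small}.
\end{proof}

Let $R$ be a complete normal local domain, and let $\Delta\ge0$ be such that $K_R+\Delta$ is $\mathbb Q$-Cartier. Then $R^+(K_R+\Delta)\cong R^+$. The pair $(R,\Delta)$ is \emph{BCM-regular} if the induced map
\[
H^d_\m(R(K_R))\to H^d_\m(R^+(K_R+\Delta))\cong H^d_\m(R^+)\to H^d_\m(\cB)
\]
is injective for every perfectoid big Cohen--Macaulay $R^+$-algebra $\cB$; see \cite{MS21} and \cite[\S5.1]{CLMST}.

\begin{theorem}\label{thm:positive}
Theorem \ref{C} holds.
\end{theorem}

\begin{proof}
Conditions (a) and (c) each imply that $R\to\Rh$ is pure. So in all three cases $R$ is normal and Cohen--Macaulay, by (R1) or by Lemma \ref{lem:normal}. We use Notation \ref{not:can} with $T=R$.

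(a)$\Rightarrow$(b). Choose $m=p^e$ such that $c=(gw)^{1/m}$ gives pure maps to all $\cB$. For each $t$, the submodule $\omega/\ux^t\omega$ of $E$ lies in a cyclic submodule $R/I$. Let $u$ represent its socle. By purity, $cu\notin I\cB$ for every $\cB$. So $\lambda_R(R^+c\,\eta_t)>0$ by Proposition \ref{prop:bcm}. For large $t$, Lemmas \ref{lem:ct} and \ref{lem:algebraize} bound this number by $\lambda(\fb/\ux)=\sg(R)$.

(b)$\Rightarrow$(a). Replacing $c$ by a multiple, we may assume $c\in R$. By \eqref{eq:small}, choose $e$ with $\lambda_R(R^+/(c^{1/p^e},\m))<\sg(R)$. Let $u$ represent a nonzero socle element of $R/I$, with $I$ an $\m$-primary ideal. The submodule of $R^+/IR^+$ generated by $u$ has length at least $\sg(R)$. So the submodule generated by $c^{1/p^e}u$ has positive length. By Proposition \ref{prop:bcm}, $c^{1/p^e}u\notin I\cB$ for every $\cB$. Since $R$ is approximately Gorenstein, the map is pure.

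(b)$\Rightarrow$(c). By Theorem \ref{thm:formula} there is $f\in R^+$ with $f^m\in\fb_m$ and $\lambda((f)/\ux)>0$. Write $\omega=R(K_R)$ and put
\[
\Delta=\tfrac1m\Div(f^m)-\Div(w)-K_R.
\]
The inclusion $f^m\omega^m\subseteq w^mR$ says that $\Delta\ge0$, and $K_R+\Delta$ is $\mathbb Q$-Cartier. Multiplication by $f/w$ identifies $R^+(K_R+\Delta)$ with $R^+$. Under this identification, the socle generator $[w/x_1\cdots x_d]$ maps to $[f/x_1\cdots x_d]\in H^d_\m(\cB)$. This class is nonzero, because $f\notin(\ux)\cB$ by Proposition \ref{prop:bcm}. So $(R,\Delta)$ is BCM-regular.

(c)$\Rightarrow$(b). Let $\phi$ be the map $\omega\to R^+(K_R+\Delta)\cong R^+$. Then $\phi(w)\notin(\ux)\cB$ for every $\cB$, so $\lambda((\phi(w))/\ux)>0$. Since $\phi(w)\in\fc_t$ for all $t$, Lemma \ref{lem:ct} gives $\sg(R)>0$.
\end{proof}

\begin{remark}
Four notions of strong BCM-regularity are proposed in \cite[\S5.3]{CLMST}. They form a chain of implications whose strongest member is (c) and whose weakest is (a). So all four are equivalent.
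\end{remark}

\section{Localization, flat extensions and semicontinuity}

We first descend chains from a completion to the ring itself. After that, a chain at a prime $P$ can be spread along $V(P)$, and this gives both Theorem \ref{D} and Theorem \ref{E}.

For a normal domain $T$, a \emph{root ideal} is an ideal of $T^+$ generated by finitely many elements, each of which has a positive power in $T$. Automorphisms over $T$ multiply such elements by roots of unity, so they preserve root ideals. The use of Artin approximation in the next lemma follows Smith's treatment of plus closure \cite{Smi94}.

\begin{lemma}\label{lem:descent}
Let $(T,\m)$ be an excellent normal local domain of residue characteristic $p$, with completion $R$ and adapted system of parameters $\ux$. If $I\subseteq J$ are root ideals containing a power of $\m$, then
\[
\lambda_R(JR^+/IR^+)=e(\ux;T)\,\tau_{T^+}(J/I).
\]
\end{lemma}

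\begin{proof}
By Theorem \ref{thm:unique}, it suffices to show the following: if $JR^+/IR^+$ has an $(\ux^{1/q})$-chain of length $n$, then so does $J/I$. The existence of such a chain is a finite system of polynomial equations with coefficients in $T^+$. Let $D$ be the localization of $T^+$ at the contraction of the maximal ideal of $R^+$. We first solve the system in $D$.

Let $T_1\subseteq T^+$ be a finite normal extension containing the coefficients. Let $T_2$ be its henselization at the prime below the maximal ideal of $D$. The ring $D$ is local and absolutely integrally closed, hence henselian, so $T_2$ maps to $D$. The ring $T_2$ is excellent and normal. Its completion maps onto $R[T_1]\subseteq R^+$, and this is an isomorphism because both are domains of the same dimension. So the given solution lies in a finite extension $S$ of $\widehat T_2$.

By \cite[8.10.5]{EGA}, $S$ descends to a finite algebra $S_3$ over a finitely generated $T_2$-subalgebra $T_3\subseteq\widehat T_2$. We may arrange that $\Spec S_3\to\Spec T_3$ is surjective and that the system has a solution in $S_3$. Artin approximation \cite[Tag 07QY]{Stacks} gives a $T_2$-algebra map $T_3\to T_2$. Then $S_3\otimes_{T_3}D$ is finite over $D$ and has a prime over $(0)$. The quotient by that prime is a finite extension domain of $D$, so it equals $D$. This solves the system in $D$.

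The resulting chain is defined over $S'_\n$, where $S'\subseteq T^+$ is finite and normal over $T$ and $\n$ is a maximal ideal. We may assume that $S'$ contains the generators of $I$, $J$ and $(\ux^{1/q})$, and that its fraction field is a normal extension of that of $T$. Let $I'\subseteq J'$ be the ideals of $S'$ with those generators; for large $S'$ the module $J'/I'$ has finite length. The $T$-automorphisms of $S'$ preserve $I'$, $J'$ and $(\ux^{1/q})$, and they permute the maximal ideals transitively. So every localization of $J'/I'$ has a chain of length $n$. The module is the product of its localizations, so it has such a chain too. Hence so does $J/I$.
\end{proof}

\subsection{Localization and flat extensions}

\begin{proposition}\label{prop:assoc}
Let $(R,\m)$ be a complete local ring of dimension $d$, and let $Q\ni p$ be a prime of height $d-1$. There is $y\in\m\setminus Q$ such that, for every $Q$-primary ideal $I$,
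\[
\lim_{n\to\infty}\frac{\ep(I+(y^n);R)}{n}=\ep(IR_Q;R_Q)\,e(y;R/Q).
\]
\end{proposition}

\begin{proof}
Put $h=d-1$. First let $R$ be a normal domain with a system of parameters $\ux,y$, where $\ux=x_1,\dots,x_h$. In mixed characteristic assume that $x_1=p$. Let $Q_i$ be the minimal primes of $(\ux)$. We prove that every ideal $I$ containing some $(\ux^N)$ satisfies
\begin{equation}\label{eq:assoc}
\lim_{n\to\infty}\frac{\ep(I+(y^n);R)}{n}=\sum_i\ep(IR_{Q_i};R_{Q_i})\,e(y;R/Q_i).
\end{equation}

Let $M$ be a finitely generated $R^+$-module killed by a power of $(\ux)$. The sequence $\lambda_R(M/y^nM)$ is subadditive, so we may put
\[
\mu(M)=\lim_n\lambda_R(M/y^nM)/n=\inf_n\lambda_R(M/y^nM)/n.
\]
This function satisfies \eqref{eq:sub}, is additive on direct sums, and vanishes on modules killed by a power of $y$.

We claim that $\mu(M)$ depends only on $M[1/y]$. Write the $y$-power torsion $K\subseteq M$ as a union of finitely generated submodules $K_a$. Using \eqref{eq:colim} and exchanging two infima gives $\mu(M/K)=\inf_a\mu(M/K_a)=\mu(M)$. Next, take two finitely generated submodules of $M[1/y]$ that generate it after inverting $y$. Each contains a copy of the other with quotient killed by a power of $y$. This proves the claim.

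Since $(R/(\ux^N))[1/y]=\prod_iR_{Q_i}/(\ux^N)$, we can write $\mu(M)=\sum_i\mu_i(M_{Q_i})$. Here $\mu_i$ is a function on finitely generated torsion $(R_{Q_i})^+$-modules that satisfies \eqref{eq:sub}. Put $U_t=R^+/(\ux^t)$, and let $c_i$ be the value of $\mu_i$ on the localization of $U_1$. For integers $a\ge1$ we have $\mu_i(U_{at})\le a^h\mu_i(U_t)$. The sum of these inequalities is an equality by (R1), so each of them is an equality. Thus $\mu_i(U_t)=c_it^h$ for all $t$, and $\mu_i\le c_i\tau_{(R_{Q_i})^+}$.

Apply this bound and Lemma \ref{lem:descent} to the localizations of $R^+/IR^+$ and of $IR^+/(\ux^N)$. The two upper bounds add up to $c_iN^h=\mu_i(U_N)$, so both are attained. Therefore
\[
\mu_i(R^+/IR^+)=c_i\,\ep(IR_{Q_i};R_{Q_i})/e(\ux;R_{Q_i}).
\]

It remains to find $c_i$. For an integer $t$, let $I_t$ be the $Q_i$-primary component of $(\ux^t)$. Apply Lemma \ref{lem:compare}(a) to $I_t+(y^n)$, divide by $n$, and let $n\to\infty$. We get
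\[
\big|c_it^h-\ell(R_{Q_i}/(\ux^t))\,e(y;R/Q_i)\big|\le r\,\ell(R_{Q_i}/(\ux^t,g))\,e(y;R/Q_i).
\]
Dividing by $t^h$ and letting $t\to\infty$ gives $c_i=e(\ux;R_{Q_i})\,e(y;R/Q_i)$. This proves \eqref{eq:assoc}.

In general, let $R_j$ be the normalization of $R/\p_j$, for the primes $\p_j$ of dimension $d$. When $\p_j\subseteq Q$, choose a sequence $\ux$ in $Q$ that generates an ideal of height $h$ in $R/\p_j$, with $x_1=p$ if $p\notin\p_j$. Choose $y\in\m$ outside the minimal primes of all these ideals. Now apply Proposition \ref{prop:base}(c) to $R$ and to $R_Q$. Components with $\p_j\not\subseteq Q$ contribute a bounded amount. For the others use \eqref{eq:assoc}, together with the identity
\[
[k_j:k]\,e(y;R_j/Q')=[k(Q'):k(Q)]\,e(y;R/Q).
\]
Here $Q'\subseteq R_j$ lies over $Q$, and $k_j$ and $k$ are the residue fields of $R_j$ and $R$.
\end{proof}

\begin{theorem}\label{thm:loc}
Theorem \ref{D} holds.
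\end{theorem}

\begin{proof}
(a) Using a chain of primes of length $\dim R/Q$ from $Q$ to $\m$, we reduce to the case $\hgt Q=\dim R-1$. Let $Q'$ be a minimal prime of $Q\widehat R$. Proposition \ref{prop:base}(b), applied to $R_Q\to\widehat R_{Q'}$, lets us assume that $R$ is complete.

Take $y$ as in Proposition \ref{prop:assoc}. Let $I\subsetneq J$, where $I$ is $Q$-primary and $J$ is $Q$-primary or the unit ideal. Apply \eqref{eq:filt} to $I+(y^n)\subseteq J+(y^n)$, divide by $n\,e(y;R/Q)$, and let $n\to\infty$. The result is
\[
\ell(J_Q/I_Q)\,\sg(R)\le\ep(I_Q;R_Q)-\ep(J_Q;R_Q)\le\ell(J_Q/I_Q)\,\ep(R).
\]
The left inequality gives $\sg(R)\le\sg(R_Q)$. The right one, with $I=Q$ and $J=R$, gives $\ep(R_Q)\le\ep(R)$.

(b) Choose a minimal prime $Q$ of $\m S$ with $\dim S/Q=\dim S/\m S$. By flatness, $\hgt Q=\dim R$ and $\hgt Q+\dim S/Q=\dim S$. Apply Proposition \ref{prop:base}(b) to $R\to S_Q$, and then apply (a) to $Q$.
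\end{proof}

\subsection{Semicontinuity}
Let $T$ be an excellent normal domain and let $Q\ni p$ be a prime. For a root ideal $J$ that contains a power of $Q$ after localizing at $Q$, we write $\lambda_Q(J)$ for the length of $(\widehat{T_Q})^+/J(\widehat{T_Q})^+$.

\begin{lemma}\label{lem:spread}
Let $P\ni p$ be a prime of $T$, and let $J$ be a root ideal such that $\lambda_P(J)$ is defined. For each $\epsilon>0$ there is $a\in T\setminus P$ with the following property. If $Q\supseteq P$ does not contain $a$, and $\uy\subseteq T$ is a system of parameters of $T_Q/PT_Q$, then
\[
\lambda_Q(J+(\uy))\le(\lambda_P(J)+\epsilon)\,e(\uy;T_Q/PT_Q).
\]
\end{lemma}

\begin{proof}
Let $h=\hgt P$, and let $\ux\subseteq P$ be an adapted system of parameters of $T_P$. By Lemma \ref{lem:descent}, the module $(T^+/J)_P$ has an $(\ux^{1/q})$-chain of length $n$ with $ne(\ux;T_P)/q^h\le\lambda_P(J)+\epsilon$. After inverting some $a\notin P$, the chain is defined over $T^+$ and $P=\sqrt{(\ux)}$.

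For $Q$ and $\uy$ as in the statement, $\ux,\uy$ is a system of parameters of $T_Q$. The chain shows that $\lambda_Q(J+(\uy))\le n\lambda_Q((\ux^{1/q},\uy))$. By (R1) and the associativity formula for multiplicities,
\[
\lambda_Q((\ux^{1/q},\uy))=q^{-h}e(\ux,\uy;T_Q)=q^{-h}e(\ux;T_P)\,e(\uy;T_Q/PT_Q).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:semi}
Theorem \ref{E} holds.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:loc}(a), the sets $\{\ep<c\}$ and $\{\sg>c\}$ are stable under generization in $V(p)$. By Nagata's criterion \cite[Theorem 24.2]{Mat86}, it suffices to prove the following. Given $P\ni p$ and $\epsilon>0$, all $Q$ in some nonempty open subset of $V(P)$ satisfy
\[
\ep(T_Q)\le\ep(T_P)+\epsilon\qquad\text{and}\qquad\sg(T_Q)\ge\sg(T_P)-\epsilon.
\]
We may invert elements outside $P$. So we assume that $T/P$ is regular and that $P$ contains every minimal prime $\p_j$ of $T$. For $Q\supseteq P$, let $\uy\subseteq T$ lift a regular system of parameters of $T_Q/PT_Q$. Then $QT_Q=(P,\uy)T_Q$.

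\emph{Hilbert--Kunz multiplicity.} Let $T_j$ be the normalization of $T/\p_j$. After shrinking, every prime of $T_j$ containing $P$ contains a prime $P'$ lying over $P$. Finite maps are closed, so we may also assume that the conclusion of Lemma \ref{lem:spread} holds for $J=PT_j^+$ on all of each $V(P')$. For each $P'$ we have
\[
\sum_{Q'}[k(Q'):k(Q)]\,e(\uy;(T_j/P')_{Q'})=[k(P'):k(P)],
\]
where $Q'\supseteq P'$ runs over the primes above $Q$. Proposition \ref{prop:base}(c), applied at $Q$ and at $P$, now gives
\[
\ep(T_Q)\le\sum_j\ell(T_{\p_j})\sum_{P'}[k(P'):k(P)]\big(\ep(PT_{j,P'};T_{j,P'})+\epsilon\big)=\ep(T_P)+C\epsilon,
\]
where $C$ depends only on $T$ and $P$.

\emph{Signature.} We may assume that $\sg(T_P)>0$. By Lemma \ref{lem:normal}, $T_P$ is normal and Cohen--Macaulay, and we may assume that $T$ is a normal domain. The henselization of $T_P$ has a canonical module \cite{Hin93}, which is isomorphic to an ideal. \'Etale maps are open, and they cannot increase the signature by Proposition \ref{prop:base}(b). So we may replace $T$ by an \'etale neighborhood of $P$ with the same residue field at $P$. We then have an ideal $\omega\subseteq T$ such that $\omega_P$ is a canonical module.

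Let $\ux\subseteq P$ be a system of parameters of $T_P$, and let $w\in\omega$ represent the socle of $(\omega/\ux\omega)_P$. Shrink so that $\ux$ is a regular sequence on $T$ and on $\omega$, and so that generators of $P$ give an exact sequence
\[
0\to T/P\xrightarrow{\,w\,}\omega/\ux\omega\to(\omega/\ux\omega)^l\to C'\to0.
\]
We may also assume that $T/(\ux)$, $\omega/\ux\omega$ and $C'$ have finite filtrations with factors $T/P$. For $Q\supseteq P$, the sequence $\uy$ is then regular on the localizations of these modules, and the displayed sequence stays exact modulo $\uy$. So $T_Q$ is Cohen--Macaulay, $\omega_Q$ is maximal Cohen--Macaulay, and the socle of $\omega_Q/(\ux,\uy)\omega_Q$ is generated by $w$. Since $\omega_Q$ is also faithful, it is a canonical module \cite[Proposition 3.3.13]{BH93}.

Apply Theorem \ref{thm:formula} to $T_P$ and clear denominators. We obtain $f_1,\dots,f_a\in T^+$ with $f_i^{m_i}\in(w^{m_i}:_T\omega^{m_i})$, such that the root ideal $J=(\ux,f_1,\dots,f_a)$ satisfies
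\[
e(\ux;T_P)-\lambda_P(J)\ge\sg(T_P)-\epsilon/2.
\]
Now apply Theorem \ref{thm:formula} to $T_Q$, with the parameters $\ux,\uy$ and the same $w$. Together with Lemma \ref{lem:spread}, it shows that all $Q$ in a nonempty open subset of $V(P)$ satisfy
\[
\sg(T_Q)\ge e(\ux,\uy;T_Q)-\lambda_Q(J+(\uy))\ge e(\ux;T_P)-\lambda_P(J)-\epsilon/2\ge\sg(T_P)-\epsilon.\qedhere
\]
\end{proof}

\section{Applications}\label{sec:app}

Following \cite{CLMST}, we say that a complete local ring is of \emph{BCM-regular type} if it is a domain satisfying condition (c) of Theorem \ref{C}.

\begin{corollary}
Let $T$ be an excellent locally equidimensional ring. The set of $Q\in V(p)$ such that $\widehat{T_Q}$ is of BCM-regular type is open in $V(p)$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:normal} and Theorem \ref{C}, this is the set where $\sg>0$. Apply Theorem \ref{E}.
\end{proof}

The next result is a mixed characteristic counterpart of Zhuang's theorem on pure subrings of klt singularities \cite{Zhu24}. It needs no $\mathbb Q$-Gorenstein hypothesis on either ring. For $\mathbb Q$-Gorenstein summands of regular rings, see \cite[\S5.3]{CLMST}.

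\begin{corollary}
Let $R\to R'$ be a pure local map of complete local domains, where $R$ has mixed characteristic and perfect residue field $k$. Suppose that $R'$ is of BCM-regular type, for example regular. Then $R$ is of BCM-regular type. If $k$ is algebraically closed and $U$ is the regular locus of $\Spec R$, then
\[
|\pi_1^{\mathrm{\acute et}}(U)|\le\frac1{\sg(R)}<\infty\qquad\text{and}\qquad|\mathrm{Cl}(R)_{\mathrm{tors}}|\le\frac1{\sg(R)}.
\]
\end{corollary}

\begin{proof}
The injection $R\to R'$ extends to $R^+\to R'^+$. Choose $A\subseteq R$ as before, and let $0\ne g\in A$ be such that $R[1/g]$ is \'etale over $A[1/g]$. By Theorem \ref{C} for $R'$, the map $R'\to\widehat{R'^+}$ with $1\mapsto g^{1/p^e}$ is pure for some $e$. So the map $R\to R^+$ with $1\mapsto g^{1/p^e}$ is pure. By \cite[Proposition 5.1.7]{CLMST}, after increasing $e$ the same holds with $R^+$ replaced by any perfectoid big Cohen--Macaulay $R^+$-algebra. Every nonzero element of $R^+$ divides such a $g$. So $R$ satisfies (a) of Theorem \ref{C}, and hence (b) and (c).

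For rings of BCM-regular type, \cite[Theorem D]{CLMST} gives the two bounds with $s^{\ux}_{\perfd}(R)$ for a suitable $\ux$. This number equals $\sg(R)$ by Theorem \ref{B}.
\end{proof}

\section{Further directions and questions}

Theorem \ref{C} does not include the two weakest conditions considered in \cite[\S5.3]{CLMST}.

\begin{question}
If $R$ is weakly BCM-regular, or merely a splinter, is $\sg(R)>0$?
\end{question}

We do not know the answer. In characteristic $p$ this asks whether weakly $F$-regular rings, or splinters, are strongly $F$-regular. For Cohen--Macaulay normal $R$, Lemma \ref{lem:ct} and Proposition \ref{prop:bcm} show that weak BCM-regularity amounts to $\lambda(\fc_t/\ux)>0$ for each $t$. The question is whether these numbers are bounded away from zero.

The quasilength formula of Theorem \ref{A} mentions neither Frobenius nor perfectoid rings, and it can be written down at primes of residue characteristic zero. Our proofs do not apply there, since they rely on almost purity and on (R1).

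\begin{question}
Do $\ep$ and $\sg$ extend to semicontinuous functions on all of $\Spec T$ by a formula of this kind?
\end{question}

\begin{thebibliography}{CFMSSTW}

\bibitem[AL03]{AL03} I.~Aberbach and G.~Leuschke, \emph{The $F$-signature and strong $F$-regularity}, Math. Res. Lett. 10 (2003).

\bibitem[Bha20]{Bha20} B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BS22]{BS22} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).

\bibitem[BH93]{BH93} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem[CFMSSTW]{CFMSSTW} H.~Cai, A.~Fayolle, L.~Ma, K.~Schwede, I.~Smirnov, K.~Tucker and J.~Waldron, \emph{Perfectoid pure and signature pairs}, arXiv:2610.22059.

\bibitem[CLMST]{CLMST} H.~Cai, S.~Lee, L.~Ma, K.~Schwede and K.~Tucker, \emph{Perfectoid signature, perfectoid Hilbert--Kunz multiplicity, and an application to local fundamental groups}, arXiv:2209.04046.

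\bibitem[CST18]{CST18} J.~Carvajal-Rojas, K.~Schwede and K.~Tucker, \emph{Fundamental groups of $F$-regular singularities via $F$-signature}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[\v CS24]{CS24} K.~\v Cesnavi\v cius and P.~Scholze, \emph{Purity for flat cohomology}, Ann. of Math. 199 (2024).

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, Publ. Math. IH\'ES 20, 24, 28, 32 (1964--1967).

\bibitem[Fal02]{Fal02} G.~Faltings, \emph{Almost \'etale extensions}, Ast\'erisque 279 (2002).

\bibitem[GR]{GR} O.~Gabber and L.~Ramero, \emph{Foundations for almost ring theory}, arXiv:math/0409584.

\bibitem[Hin93]{Hin93} V.~Hinich, \emph{Rings with approximation property admit a dualizing complex}, Math. Nachr. 163 (1993).

\bibitem[Hoc77]{Hoc77} M.~Hochster, \emph{Cyclic purity versus purity in excellent Noetherian rings}, Trans. Amer. Math. Soc. 231 (1977).

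\bibitem[HH91]{HH91} M.~Hochster and C.~Huneke, \emph{Tight closure and elements of small order in integral extensions}, J. Pure Appl. Algebra 71 (1991).

\bibitem[HH92]{HH92} M.~Hochster and C.~Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. 135 (1992).

\bibitem[HH95]{HH95} M.~Hochster and C.~Huneke, \emph{Applications of the existence of big Cohen--Macaulay algebras}, Adv. Math. 113 (1995).

\bibitem[HH09]{HH09} M.~Hochster and C.~Huneke, \emph{Quasilength, latent regular sequences, and content of local cohomology}, J. Algebra 322 (2009).

\bibitem[HL02]{HL02} C.~Huneke and G.~Leuschke, \emph{Two theorems about maximal Cohen--Macaulay modules}, Math. Ann. 324 (2002).

\bibitem[Izu85]{Izu85} S.~Izumi, \emph{A measure of integrity for local analytic algebras}, Publ. Res. Inst. Math. Sci. 21 (1985).

\bibitem[Kun76]{Kun76} E.~Kunz, \emph{On Noetherian rings of characteristic $p$}, Amer. J. Math. 98 (1976).

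\bibitem[KS18]{KS18} K.~Kurano and K.~Shimomoto, \emph{An elementary proof of Cohen--Gabber theorem in the equal characteristic $p>0$ case}, Tohoku Math. J. 70 (2018).

\bibitem[Lyu]{Lyu} S.~Lyu, \emph{Uniform bounds in excellent $\mathbf F_p$-algebras and applications to semi-continuity}, preprint, 2023.

\bibitem[Ma26]{Ma26} L.~Ma, \emph{A short proof of Serre positivity}, arXiv:2611.31796.

\bibitem[MS21]{MS21} L.~Ma and K.~Schwede, \emph{Singularities in mixed characteristic via perfectoid big Cohen--Macaulay algebras}, Duke Math. J. 170 (2021).

\bibitem[Mat86]{Mat86} H.~Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[Mon83]{Mon83} P.~Monsky, \emph{The Hilbert--Kunz function}, Math. Ann. 263 (1983).

\bibitem[OAI26]{OAI26} OpenAI, \emph{Positivity of Serre's intersection multiplicity}, preprint, 2026, github.com/openai/math.

\bibitem[Pol18]{Pol18} T.~Polstra, \emph{Uniform bounds in $F$-finite rings and lower semi-continuity of the $F$-signature}, Trans. Amer. Math. Soc. 370 (2018).

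\bibitem[RVS]{RVS} S.~Rodr\'iguez-Villalobos and K.~Schwede, \emph{The Brian\c con--Skoda theorem via weak functoriality of big Cohen--Macaulay algebras}, arXiv:2406.02433.

\bibitem[SS10]{SS10} K.~Schwede and K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. 224 (2010).

\bibitem[Smi16]{Smi16} I.~Smirnov, \emph{Upper semi-continuity of the Hilbert--Kunz multiplicity}, Compos. Math. 152 (2016).

\bibitem[Smi94]{Smi94} K.~E.~Smith, \emph{Tight closure of parameter ideals}, Invent. Math. 115 (1994).

\bibitem[Stacks]{Stacks} \emph{The Stacks Project}, stacks.math.columbia.edu.

\bibitem[Tuc12]{Tuc12} K.~Tucker, \emph{$F$-signature exists}, Invent. Math. 190 (2012).

\bibitem[Yao06]{Yao06} Y.~Yao, \emph{Observations on the $F$-signature of local rings of characteristic $p$}, J. Algebra 299 (2006).

\bibitem[Zhu24]{Zhu24} Z.~Zhuang, \emph{Direct summands of klt singularities}, Invent. Math. 237 (2024).

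\end{thebibliography}

\end{document}
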